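\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\def\HH{{\mathbb H}^{n+1}}
\def\RR{{\mathbb R}}
\def\eps{\varepsilon}
\def\la{\lambda}
\def\La{\Lambda}
\def\om{\omega}
\def\mm{\mathfrak m}
\def\lan{\langle}
\def\ran{\rangle}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\dist{\operatorname{dist}}
\def\one{\mathbf 1}

\begin{document}

\title[The $L^2$ Conjecture in Hyperbolic Space]{Simon's $L^2$ Conjecture Holds for Schr\"odinger Operators in Hyperbolic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the hyperbolic analogue of Simon's $L^2$ conjecture in every dimension: if $V$ is bounded and real valued and $\int_{\HH}V^2e^{-nr}\,dv<\infty$, then $\Delta+V$ has absolutely continuous spectrum of infinite multiplicity at almost every energy above $n^2/4$. The Euclidean conjecture was recently disproved by Becker and Yang. It is enough for $V$ to be square integrable in tubes around a set of geodesic rays of positive measure, and the metric may be perturbed as well. As an application, we obtain the same conclusion for the Laplacian of a complete, simply connected, negatively curved surface whose curvature is $-1+O(r^{-\gamma})$ with $\gamma>1/2$.
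\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A wave that travels through a slowly decaying potential accumulates an unbounded phase, and it is a basic question whether it still escapes to infinity. In spectral terms, one asks how slowly a potential may decay without destroying the absolutely continuous spectrum of the Laplacian.

In one dimension the answer is known. Christ and Kiselev \cite{CK} and Remling \cite{Rem} showed that this spectrum survives if $V=O(|x|^{-\gamma})$ with $\gamma>\frac12$, and Deift and Killip \cite{DK} showed that $V\in L^2$ suffices. It may disappear when $\gamma=\frac12$ \cite{KU,KLS}. Simon \cite[Problem 8]{Sim} conjectured that in $\RR^d$, $d\geq2$, there is absolutely continuous spectrum of infinite multiplicity on $[0,\infty)$ whenever
\begin{equation}\label{simon}
\int_{\RR^d}V(x)^2(1+|x|)^{1-d}\,dx<\infty .
\end{equation}
In words, the mean of $V^2$ over the sphere of radius $r$ should be integrable in $r$. Positive results were obtained under additional assumptions on the oscillation or the angular regularity of $V$, see \cite{Den1,LNS,Per} and the survey \cite{Den3}. Becker and Yang \cite{BY} have now shown that the conjecture is false.

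We prove that the same statement is true in hyperbolic space. The closest earlier result concerns the discrete Laplacian on the Cayley tree. There the conjecture was proved by Denisov \cite{Den2}, and Denisov and Kiselev \cite{DenK} showed that it suffices for $V$ to be square summable along a set of paths of positive probability. Those proofs use the factorization of the Green function along the unique path between two vertices, which is not available on a manifold.

In hyperbolic space and on asymptotically hyperbolic manifolds, the results we know for non-radial perturbations require roughly the decay $1/r$, or else conditions on derivatives, see \cite{MM,IK,Kum,IS}. They rest on the limiting absorption principle. That principle fails for the class considered here, since radial potentials that decay slightly more slowly than $1/r$ can already produce singular continuous spectrum \cite{Kis}. As far as we know, the persistence of the absolutely continuous spectrum was not known in hyperbolic space under the bound $V=O(r^{-\gamma})$ for any $\gamma<1$.

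Our starting point is the work of S\'a Barreto \cite{SB} on high energy phase shifts in hyperbolic space, which builds on that of Bulger and Pushnitski \cite{BP}. He uses the first Born approximation, identifies its leading term with the geodesic $X$-ray transform of the potential by means of the explicit Poisson kernel, and controls the remainder by resolvent and Poisson operator estimates. His small parameter is the inverse of the frequency. Here the frequency stays bounded and the $X$-ray transform may diverge, so we apply the approximation to one segment of a geodesic at a time. The small parameter is the size of the potential near that segment. The remainders turn out to be quadratic, and hence summable. After averaging over geodesics, the leading terms add up to an $X$-ray transform, which only changes the phase.

We also borrow several other ideas. The passage from complex to real energies through the harmonic measure of a triangle is due to Killip \cite{Kil}, and it was applied to multidimensional amplitudes by Denisov \cite{Den1}. Averaging the logarithm of the amplitude over paths comes from \cite{Den2,DenK}. Proposition \ref{prop-prop} is modeled on the Hartman--Wintner theorem for ordinary differential equations \cite{HW}. Our way of measuring a perturbation of the metric resembles that of Fefferman, Kenig and Pipher \cite{FKP}.

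\section{The Statement of the Main Results}

Let $n\geq1$. We use the upper half-space model
\[
\HH=\{w=(x,y):x\in\RR^n,\ y>0\},\qquad g_0=\frac{dx^2+dy^2}{y^2},\qquad dv=\frac{dx\,dy}{y^{n+1}} .
\]
We write $|w|$ for the Euclidean norm, $d(w,w')$ for the hyperbolic distance, and $r=d(w,(0,1))$. Laplacians are nonnegative, and the spectrum of $\Delta_{g_0}$ is $[\frac{n^2}4,\infty)$. A sphere of large radius $r$ has area comparable to $e^{nr}$, so the counterpart of \eqref{simon} is condition \eqref{L2} below.

\begin{theorem}\label{main}
Let $V\in L^\infty(\HH)$ be real valued and suppose that
\begin{equation}\label{L2}
\int_{\HH}V^2e^{-nr}\,dv<\infty .
\end{equation}
Then the absolutely continuous part of $\Delta_{g_0}+V$ has infinite multiplicity at almost every $E>\frac{n^2}4$. In particular, this holds if $|V|\leq C(1+r)^{-\gamma}$ with $\gamma>\frac12$.
\end{theorem}

The exponent $\frac12$ is sharp. For a radial potential, separation of variables gives the operators $-\partial_r^2+\frac{n^2}4+V(r)+c_l\sinh^{-2}r$. The last term is integrable at infinity and does not affect the absolutely continuous spectrum. So the examples of \cite{KU,KLS} give potentials $V=O(r^{-1/2})$ for which this spectrum is empty.

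Theorem \ref{main} is a special case of a local result. Let $(M,g)$ be a complete Riemannian manifold, let $V\in L^\infty(M)$ be real valued, and let $H=\Delta_g+V$. Suppose that an open subset of $M$ is identified, by a diffeomorphism, with
\begin{equation}\label{patch}
\mathcal U=\{w\in\HH:|w|<4\},\quad\text{and that}\quad C^{-1}g_0\leq g\leq Cg_0\ \text{ in }\mathcal U .
\end{equation}
Let $(\tilde g,\tilde V)$ be equal to $(g,V)$ in $\mathcal U$ and to $(g_0,0)$ in $\HH\setminus\mathcal U$. We measure the perturbation by the bounded function
\[
\mm(w)=|\tilde V(w)|+\sup_{d(w,w')<1}|\tilde g-g_0|_{g_0}(w') .
\]
For $\xi\in\RR^n$, the cone $\mathcal C(\xi)=\{|x-\xi|<y<1\}$ is a tube of fixed hyperbolic width around the vertical geodesic ray that ends at $\xi$.

Given $f_1,\dots,f_N\in L^2(M)$, let $\mu_{il}(\cdot)=(\one_{(\cdot)}(H)f_i,f_l)_{L^2(M)}$ be their matrix of spectral measures, and let $\mu'(E)$ be the density of its absolutely continuous part.

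\begin{theorem}\label{local}
Assume \eqref{patch}, and suppose that
\begin{equation}\label{cone}
\int_{\mathcal C(\xi)}\mm^2\,dv<\infty
\end{equation}
for all $\xi$ in a subset of $\{|\xi|<1\}$ of positive Lebesgue measure. Then, for every $N$ and every compact interval $\mathcal I\subset(\frac{n^2}4,\infty)$, there are $f_1,\dots,f_N\in L^2(M)$ such that
\begin{equation}\label{szego}
\int_{\mathcal I}\log\det\mu'(E)\,dE>-\infty .
\end{equation}
Consequently, the absolutely continuous part of $H$ has infinite multiplicity at almost every $E>\frac{n^2}4$.
\end{theorem}

No bounds on the derivatives of $g$ or $V$ are assumed. The theorem applies, for example, to perturbations of any complete hyperbolic manifold whose limit set is not the whole sphere.

\subsection{An Application to Surfaces}

In two dimensions the hypothesis can be read off from the curvature.

\begin{theorem}\label{surface}
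Let $(M,g)$ be a complete, simply connected surface with Gauss curvature $\kappa<0$. Suppose that $|\kappa+1|\leq C(1+d_g(o,\cdot))^{-\gamma}$ for some $o\in M$ and $\gamma>\frac12$. Then the absolutely continuous part of $\Delta_g$ has infinite multiplicity at almost every $E>\frac14$.
\end{theorem}

These theorems do not exclude embedded singular spectrum. Jitomirskaya and Liu \cite{JL} constructed manifolds with dense embedded eigenvalues whose radial curvature tends to $-1$ almost as fast as $1/r$.

\section{An Outline of the Proof of Theorem \ref{local}}

Fix a compact interval $I\subset(0,\infty)$. Throughout the paper,
\begin{equation}\label{param}
\re\la\in I,\qquad 0<\eps=\im\la\leq\tfrac12,\qquad s=\tfrac n2-i\la,\qquad z=s(n-s)=\tfrac{n^2}4+\la^2 ,
\end{equation}
and $\sigma=\re s=\frac n2+\eps$.

Let $u=(H-z)^{-1}f$. Near the point $(\xi,e^{-T})$ we compare $u$ with a multiple $a_T(\xi,\la)\,y^s$ of the free outgoing wave. The amplitude $a_T$ is holomorphic in $\la$. For $T\sim1/\eps$, its mean square in $\xi$ and $T$ is controlled by the Poisson integral of the spectral measure of $f$. So we need a lower bound for $a_T$ near the real axis that is uniform in $T$.

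In Section \ref{sec-born} we show that $\log|a_T|+\re\La_T$ is bounded above by a quadratic expression in the perturbation, where $\La_T$ is the first Born term. In Section \ref{sec-xray} we show that, up to an error bounded uniformly in $T$, the average of $\La_T$ in $\xi$ is $\frac{i}{2\la}$ times an averaged $X$-ray transform. This main term is purely imaginary for real $\la$. All these bounds deteriorate as $\eps\downarrow0$, but only like a power of $1/\eps$. Such a power is integrable against the harmonic measure on the two upper sides of a flat triangle with base $I$. A lower bound at one interior point therefore gives a lower bound on the base.

The dependence on $\eps$ is essential, and we track it with the following convention. The letters $C$ and $c$ denote positive constants independent of $\la$, $\xi$, $j$ and $T$. \emph{The letter $K$ denotes a quantity of the form $C\eps^{-k}\geq1$, where $k\geq 0$ depends only on $n$.} All of them may change from line to line. Gradients and Sobolev norms refer to $g_0$ unless $M$ is indicated.

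\section{Coordinates Adapted to a Geodesic}

For $\xi\in\RR^n$ we define
\[
t=-\log|(x-\xi,y)|,\qquad \om=ye^{t}=\Bigl(1+\frac{|x-\xi|^2}{y^2}\Bigr)^{-1/2} .
\]
On the vertical geodesic that ends at $\xi$, $t$ is the arclength and $\om=1$. For $j\in\RR$, let $w_j=(\xi,e^{-j})$ and $S_j=\{j\leq t\leq j+1\}$. From
\begin{equation}\label{dist}
2\cosh d(w,w')=\frac{|x-x'|^2+y^2+y'^2}{yy'}
\end{equation}
and direct computation we get
\begin{equation}\label{geom}
|\nabla t|=\om,\qquad \cosh d(w,w_j)=\frac{\cosh(t-j)}{\om},\qquad \int_{S_j}\om^\beta\,dv\leq\frac{C}{\beta-n}\quad(n<\beta\leq n+2).
\end{equation}
For the last bound, use the isometry $w\mapsto e^j(x-\xi,y)$ to reduce to $\xi=0$ and $j=0$. Then $|w|\leq1$ and $\om\leq ey$ on $S_0$. We will use this reduction repeatedly.

The size of the perturbation near $w_j$, and its total size beyond $w_j$, are measured by
\[
q_j=\Bigl(\int\mm^2\,(\cosh d(w,w_j))^{-2\sigma}dv\Bigr)^{1/2},\qquad
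Q_j(\xi,\eps)=\int\mm^2\,\om^{2\sigma}\min(1,e^{t-j})\,dv .
\]
By \eqref{geom}, $q_j\leq K$. Since $2\sigma\geq1$, we also have
\begin{equation}\label{sumq}
\sum_\nu q_{j_\nu}^2\leq CQ_j\qquad\text{if } j\leq j_0 \text{ and } j_{\nu+1}\geq j_\nu+1 .
\end{equation}

The next lemma is the only place where \eqref{cone} is used directly. Its proof is the classical argument with a sawtooth region and a Marcinkiewicz integral, see \cite{Ste}.

\begin{lemma}\label{lem-F}
There is a compact set $F\subset\{|\xi|<1\}$ of positive measure such that, with $\Omega=\{y<1,\ \dist(x,F)<y/2\}$,
\begin{equation}\label{saw}
\int_\Omega\mm^2\,\frac{dx\,dy}y<\infty,\qquad
\int_F\int_{\{y<1\}\setminus\Omega}\om^{2\sigma}\,dv\,d\xi\leq K,\qquad
\int_FQ_0(\xi,\eps)\,d\xi\leq K .
\end{equation}
\end{lemma}

\begin{proof}
Choose a set $F_0\subset\{|\xi|<1\}$ of positive measure on which the integral in \eqref{cone} is bounded. By the Lebesgue density theorem, there is a compact $F\subset F_0$ of positive measure such that $|\{\xi'\in F_0:|\xi'-\xi|<y/2\}|\geq cy^n$ for all $\xi\in F$ and $y<1$. Then each $(x,y)\in\Omega$ lies in $\mathcal C(\xi')$ for a set of $\xi'\in F_0$ of measure at least $cy^n$. Integrating \eqref{cone} over $F_0$ gives the first bound.

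Put $D(x)=\dist(x,F)$. On $\{y<1\}\setminus\Omega$ we have $y\leq\min(2D(x),1)$. Since $\om^{2\sigma}dv\leq y^{2\eps-1}|x-\xi|^{-n-2\eps}dx\,dy$, the second integral is at most
\[
\frac C\eps\int_{\RR^n\setminus F}\int_F\frac{\min(D(x),1)^{2\eps}}{|x-\xi|^{n+2\eps}}\,d\xi\,dx .
\]
On the bounded set where $D(x)\leq1$, we integrate first over $\{\xi:|x-\xi|\geq D(x)\}$. Where $D(x)>1$, we integrate first in $x$. Both parts are $O(\eps^{-2})$.

For the third bound we split the domain of integration of $Q_0$ in three. The region $\{y\geq1\}$ lies in $\{t\leq0\}$, and contributes at most $K$ by \eqref{geom}. The region $\{y<1\}\setminus\Omega$ is covered by the second bound. On $\Omega$ we use $\int\om^{2\sigma}d\xi\leq Cy^n/\eps$ and the first bound.
\end{proof}

\section{The Resolvent and the Poisson Kernel}

Write $dv_{\tilde g}=J\,dv$, and let $A=J\tilde g^{-1}$, regarded as a real symmetric matrix in the $g_0$-orthonormal frame $(y\partial_x,y\partial_y)$. Let $\lan\cdot,\cdot\ran$ be the bilinear pairing of $H^{-1}(\HH)$ and $H^1(\HH)$. We define $L_0,W:H^1\to H^{-1}$ by
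\begin{align*}
\lan L_0u,\phi\ran&=\int(\nabla u\cdot\nabla\phi-zu\phi)\,dv,\\
\lan Wu,\phi\ran&=\int\bigl((A-1)\nabla u\cdot\nabla\phi+(\tilde VJ-z(J-1))u\phi\bigr)\,dv,
\end{align*}
and we keep this notation whenever the integrals converge absolutely. The coefficients of $W$ are bounded pointwise by $C\mm$. The operator $L=L_0+W$ equals $J(\Delta_{\tilde g}+\tilde V-z)$, where $\Delta_{\tilde g}$ is defined by its quadratic form. Since $\im z\geq c\eps$, the spectral theorem gives
\begin{equation}\label{res}
\|L_0^{-1}\|_{H^{-1}\to H^1}+\|L^{-1}\|_{H^{-1}\to H^1}+\|(H-z)^{-1}\|_{H^{-1}(M)\to H^1(M)}\leq C\eps^{-1}.
\end{equation}
We will need no other estimate for the perturbed resolvents.

The kernel of $R_0=L_0^{-1}$ is known explicitly, see \cite[Lemma 2.1]{GZ}. With $d=d(w,w')$,
\begin{equation}\label{kernel}
R_0(w,w')=\mathbf c(s)\,(2\cosh d)^{-s}\,G_s(\cosh^{-2}d),\qquad \mathbf c(s)=\frac{\Gamma(s)}{2\pi^{n/2}\,\Gamma(s-\frac n2+1)} .
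\end{equation}
Here $G_s(\tau)$ is holomorphic in $|\tau|<1$, locally bounded there uniformly in the range \eqref{param}, and $G_s(0)=1$. In this range $|\mathbf c(s)|$ is bounded above and below. For $d\geq1$, the kernel and its derivatives of order at most one in each variable are $O(e^{-\sigma d})$.

\subsection{The Amplitudes}

The function $y^s=e^{-st}\om^s$ and the Poisson kernel
\[
P=\Bigl(\frac{y}{|x-\xi|^2+y^2}\Bigr)^s=e^{st}\om^s
\]
both solve $L_0u=0$, and both satisfy $|\nabla u|=|s||u|$. By \eqref{geom}, they belong to $H^1(S_j)$ for every $j$, and $\|y^s\|_{H^1(t>j)}\leq Ke^{-\sigma j}$.

Fix a smooth $\chi:\RR\to[0,1]$, supported in $(0,\infty)$ and equal to $1$ on $[1,\infty)$, and put $\chi_j=\chi(t-j)$. Then
\begin{equation}\label{comm}
\lan[L_0,\chi_j]u,\phi\ran=\int_{S_j}\nabla\chi_j\cdot(u\nabla\phi-\phi\nabla u)\,dv,\qquad|\nabla\chi_j|\leq C\om .
\end{equation}
We define the amplitude of $u$ at depth $j$, and the corresponding error, by
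\[
a_j(u)=\mathbf c(s)\lan[L_0,\chi_j]u,P\ran,\qquad b_j(u)=e^{\sigma j}\|u-a_j(u)y^s\|_{H^1(t>j)} .
\]
We write $a_j(u;\xi)$ when the geodesic has to be specified. By \eqref{geom} and \eqref{comm},
\begin{equation}\label{crude}
|a_j(u)|+b_j(u)\leq Ke^{\sigma j}\|u\|_{H^1(t>j)} .
\end{equation}
After averaging in $\xi$ and in the depth, no power of $\eps$ is lost.

\begin{lemma}\label{lem-flux}
For every $u\in H^1(\HH)$,
\[
\int_{1/\eps}^{2/\eps}\int_{\RR^n}|a_T(u;\xi)|^2\,d\xi\,dT\leq C\|u\|_{H^1}^2 .
\]
\end{lemma}

\begin{proof}
We have $\int_{S_T}\om^{1+2\sigma}dv\leq C$. So \eqref{comm} and the Cauchy--Schwarz inequality give
\[
|a_T(u;\xi)|^2\leq Ce^{2\sigma T}\int_{S_T}\om\,(|u|^2+|\nabla u|^2)\,dv .
\]
For fixed $w$, the set of $\xi$ for which $w\in S_T$ has measure at most $Ce^{-nT}$. It is empty unless $ye^T\leq1$, and on it $\om\leq Cye^T$. To conclude, note that $e^{(2\sigma-n)T}\leq e^4$ and $\int_{\{T:\,ye^T\leq1\}}ye^T\,dT=1$.
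\end{proof}

\subsection{Two Estimates for the Free Solution}

The first estimate says that a free wave with zero amplitude decays faster than $y^s$ as it approaches $\xi$.

\begin{lemma}\label{lem-free}
Let $v\in H^1(S_0)$ and $v_0=R_0[L_0,\chi_0]v$. In the region $t\geq2$,
\begin{equation}\label{free}
|v_0-a_0(v)y^s|+|\nabla(v_0-a_0(v)y^s)|\leq Ce^{-t}y^\sigma\|v\|_{H^1(S_0)} .
\end{equation}
Moreover, $a_j(y^s)=1$. If $f$ is bounded and has compact support in $\{t<j\}$, then $a_j(R_0f)=\mathbf c(s)\int fP\,dv$.
\end{lemma}

\begin{proof}
Take $\xi=0$. Let $|w|\leq e^{-2}$ and $w'\in S_0$, so that $d(w,w')\geq1$ and $|w-w'|\geq c$. By \eqref{dist} and \eqref{kernel}, $R_0(w,w')=\mathbf c(s)\,y^sP(w')\,\mathcal E(w,w')$, where
\[
\mathcal E(w,w')=\Bigl(\frac{|w'|^2}{|x-x'|^2+y^2+y'^2}\Bigr)^sG_s\Bigl(\frac{4y^2y'^2}{(|x-x'|^2+y^2+y'^2)^2}\Bigr).
\]
This function has bounded Euclidean derivatives of each order, and $\mathcal E(0,w')=1$. Hence $\mathcal E-1$ and its hyperbolic derivatives of order at most one in each variable are $O(|w|)=O(e^{-t})$. Substituting in \eqref{comm}, and using $\int_{S_0}\om^{2+n}dv\leq C$, we obtain \eqref{free}.

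For the other statements we may take $j=0$. If $v=y^s$ or $v=R_0f$, then $\chi_0v\in H^1$ and $\chi_0L_0v=0$, so $v_0=\chi_0v$. By \eqref{free}, $a_0(v)=\lim_{y\to0}y^{-s}v(0,y)$. This limit is $1$ in the first case, and it is given by \eqref{kernel} in the second.
\end{proof}

The operator $W$ need not have small norm when $q_0$ is small, because $\mm$ may be large far from $w_0$. The second estimate shows that $W$ is nevertheless small on the functions to which we will apply it.

\begin{lemma}\label{lem-small}
Let $\theta=\frac{2}{(n+1)(n+2)}$. With $v$ and $v_0$ as in Lemma \ref{lem-free},
\[
\|Wv_0\|_{H^{-1}}+\|[W,\chi_0]v\|_{H^{-1}}\leq Kq_0^\theta\,\|v\|_{H^1(S_0)} .
\]
\end{lemma}

\begin{proof}
Normalize $\|v\|_{H^1(S_0)}=1$. The left side is at most $K$, and it vanishes if $q_0=0$. So we may assume that $0<q_0<1$. Let $\tau=q_0^\theta$, and let $B\subset B'\subset B''$ be the balls with center $w_0$ and radii $\log\frac1\tau$, $\log\frac1\tau+1$ and $\log\frac1\tau+2$. Then $\|\mm\|_{L^2(B'')}\leq C\tau^{-\sigma}q_0$. The definition of $\mm$ and the boundedness of $V$ give
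\[
\sup_{B'}\bigl(|A-1|+|J-1|\bigr)+\|\tilde V\|_{L^{n+1}(B')}\leq C\tau^{-\sigma}q_0+C(\tau^{-\sigma}q_0)^{\frac2{n+1}}\leq C\tau .
\]
In the last step we used that $2\sigma\leq n+1$ and $q_0\leq q_0^{2/(n+1)}=\tau^{n+2}$. Since $H^1(\HH)\subset L^{2(n+1)/n}$, the part of $W$ given by integration over $B'$ has norm at most $C\tau$ from $H^1$ to $H^{-1}$.

By \eqref{geom}, $|\nabla\chi_0|\leq C\tau$ outside $B$. The functional $[W,\chi_0]v$ is given by \eqref{comm} with $(A-1)\nabla\chi_0$ in place of $\nabla\chi_0$, so its norm is at most $C\tau$.

Now split the integral in \eqref{comm} into its parts inside and outside $B$, and write $v_0=v_1+v_2$ accordingly. By \eqref{res}, $\|v_1\|_{H^1}\leq K$ and $\|v_2\|_{H^1}\leq K\tau$. It remains to estimate $Wv_1$ outside $B'$. There \eqref{kernel} gives
\[
|v_1|+|\nabla v_1|\leq C\operatorname{vol}(B)^{1/2}\,\tau^{-\sigma}e^{-\sigma d(w,w_0)}\leq C\tau^{-2\sigma}e^{-\sigma d(w,w_0)} ,
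\]
so this part has norm at most $C\tau^{-2\sigma}q_0\leq C\tau$.
\end{proof}

\section{The Born Approximation Along a Geodesic}\label{sec-born}

The first Born term between the depths $j$ and $T>j$ is
\begin{equation}\label{born}
\La_{j,T}(\xi,\la)=\mathbf c(s)\,\lan Wy^s,(\chi_j-\chi_T)P\ran .
\end{equation}
It is additive: $\La_{j,j'}+\La_{j',T}=\La_{j,T}$. We first consider a single step, whose length is logarithmic in $1/\eps$.

\begin{lemma}\label{lem-step}
There is $h_0=C+k\log\frac1\eps\geq2$, with $k$ depending only on $n$, for which the following holds. Let $u\in H^1(\HH)$ satisfy $Lu=0$ in $\{t>j\}$. Let $j'=j+h$ with $h_0\leq h\leq2h_0$, and let $\ell=\La_{j,j'}$. Then $|\ell|\leq Kq_j$, and
\begin{align}
|a_{j'}(u)-(1-\ell)a_j(u)|&\leq Kq_j\,b_j(u),\label{stepa}\\
b_{j'}(u)&\leq\bigl(\tfrac18+Kq_j^\theta\bigr)b_j(u)+Kq_j\,|a_j(u)| .\label{stepb}
\end{align}
\end{lemma}

\begin{proof}
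The isometry $w\mapsto e^j(x-\xi,y)$ multiplies the amplitudes by $e^{-sj}$ and the errors by $e^{-\sigma j}$, and it preserves $\ell$ and $q_j$. So we may assume that $j=0$. For the moment let $h\geq2$ be arbitrary. We drop $u$ from the notation, and put $\vartheta=\chi_0-\chi_h$ and $v=u-a_0y^s$.

We have $\lan L_0(\vartheta u),P\ran=0$, because $L_0P=0$ and $P\in H^1(0<t<h+1)$. We also have $\lan Lu,\vartheta P\ran=0$. Therefore
\[
a_0-a_h=\mathbf c(s)\lan[L_0,\vartheta]u,P\ran=\mathbf c(s)\lan Wu,\vartheta P\ran=\ell a_0+\mathbf c(s)\lan Wv,\vartheta P\ran .
\]
On the support of $\vartheta$, \eqref{geom} gives $|P|\leq Ce^{2\sigma h}(\cosh d(w,w_0))^{-\sigma}$. Hence
\[
|\lan W\phi,\vartheta P\ran|\leq Ce^{2\sigma h}q_0\|\phi\|_{H^1(t>0)} .
\]
Taking $\phi=y^s$ and $\phi=v$, we find that
\begin{equation}\label{a1}
|\ell|\leq Ke^{2\sigma h}q_0,\qquad|a_h-(1-\ell)a_0|\leq Ce^{2\sigma h}q_0b_0 .
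\end{equation}

Next let $v_0=R_0[L_0,\chi_0]v$. Since $\chi_0Lv=-a_0\chi_0Wy^s$,
\[
L(\chi_0v-v_0)=[W,\chi_0]v-Wv_0-a_0\chi_0Wy^s .
\]
In $\{t>0\}$ we have $y\leq1/\cosh d(w,w_0)$, so $\|\chi_0Wy^s\|_{H^{-1}}\leq Cq_0$. By \eqref{res} and Lemma \ref{lem-small},
\[
\|\chi_0v-v_0\|_{H^1}\leq K(q_0^\theta b_0+q_0|a_0|).
\]
On the other hand $a_0(v)=0$, so Lemma \ref{lem-free} gives $\|v_0\|_{H^1(t>h)}\leq Ke^{-(\sigma+1)h}b_0$. Finally,
\[
b_h\leq e^{\sigma h}\|v\|_{H^1(t>h)}+K|a_h-a_0| .
\]
We combine these bounds with \eqref{a1} and with $q_0\leq Kq_0^\theta$, and obtain
\begin{equation}\label{b1}
b_h\leq K_0e^{-h}b_0+Ke^{2\sigma h}(q_0^\theta b_0+q_0|a_0|),
\end{equation}
where $K_0\geq1$ has the same form as $K$, and neither depends on $h$. Set $h_0=\log(8K_0)$. For $h\leq2h_0$ the factor $e^{2\sigma h}$ is at most $(8K_0)^{2n+2}$, and can be absorbed in $K$. The lemma follows from \eqref{a1} and \eqref{b1}.
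\end{proof}

Thus each step with small $q_j$ contracts the error $b_j$ and adds a term of order $q_j|a_j|$ to it. The error enters the next amplitude with another factor $q_j$. This is why the accumulated remainder is quadratic.

\begin{prop}\label{prop-prop}
Let $u\in H^1(\HH)$ satisfy $Lu=0$ in $\{t>j\}$, and let $T\geq j+h_0$. Then
\begin{equation}\label{upper}
|e^{\La_{j,T}}a_T(u)|\leq\bigl(|a_j(u)|+b_j(u)\bigr)\,e^{KQ_j} .
\end{equation}
Moreover, there is $K$ such that, if $\beta\geq1$, $b_j(u)\leq\beta|a_j(u)|$ and $K\beta^2Q_j\leq1$, then
\begin{equation}\label{lower}
|e^{\La_{j,T}}a_T(u)|\geq\tfrac13|a_j(u)| .
\end{equation}
\end{prop}

\begin{proof}
Divide $[j,T]$ into equal intervals $[j_\nu,j_{\nu+1}]$ with length between $h_0$ and $2h_0$. In a given step we write $a,b$ for the initial values, $a',b'$ for the final ones, $q=q_{j_\nu}$ and $\ell=\La_{j_\nu,j_{\nu+1}}$. Let $K_1$ be the $K$ of Lemma \ref{lem-step}, and put $p=p_\nu=K_1q$. We call the step good if $K_1q^\theta\leq\frac18$ and $p\leq\frac1{10}$. In a good step,
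\begin{equation}\label{good}
|\ell|\leq p,\qquad|a'-(1-\ell)a|\leq pb,\qquad b'\leq\tfrac14b+p|a| .
\end{equation}
It follows that
\begin{align*}
|a'|^2+b'^2&\leq\bigl((1+4p^2)|1-\ell|^2+2p^2\bigr)|a|^2+\bigl(\tfrac14+p^2+\tfrac18\bigr)b^2\\
&\leq(1-2\re\ell+8p^2)(|a|^2+b^2).
\end{align*}
In any other step $q\geq1/K$, and Lemma \ref{lem-step} still gives $|\ell|\leq K$ and $|a'|^2+b'^2\leq K(|a|^2+b^2)$. So, after enlarging $K$, in every step
\[
|a'|^2+b'^2\leq e^{-2\re\ell+Kq^2}(|a|^2+b^2).
\]
We multiply these inequalities and use \eqref{sumq} to get \eqref{upper}.

To prove \eqref{lower} we may assume that $a_j(u)\neq0$. By \eqref{sumq}, we can choose $K$ so that the hypothesis makes every step good and gives $\sum p_\nu^2\leq c_0^2\beta^{-2}$. Here $c_0\leq\frac1{10}$ is an absolute constant to be fixed below. Let $\rho_\nu=b/|a|$ at the beginning of step $\nu$. If $\rho_\nu\leq\beta$, then $p_\nu\rho_\nu\leq\frac1{10}$, and \eqref{good} gives $|a'/a-1|\leq\frac15$ and
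\[
\rho_{\nu+1}\leq\tfrac12\rho_\nu+2p_\nu\leq\beta,\qquad \log|a'/a|\geq-\re\ell-C(p_\nu^2+p_\nu\rho_\nu).
\]
By induction these inequalities hold at every step. The first one implies that $\sum\rho_\nu^2\leq C\beta^2$, and so $\sum(p_\nu^2+p_\nu\rho_\nu)\leq Cc_0$. If $c_0$ is small enough, summing the second one proves \eqref{lower}.
\end{proof}

\section{The Born Term and the Geodesic $X$-Ray Transform}\label{sec-xray}

The term $\La_{j,T}$ is linear in the perturbation, and it need not stay bounded as $T\to\infty$. We now compute its average over a set of geodesics. Fix an even, nonnegative $\psi\in C_0^\infty(\RR^n)$ with integral one, and put $\psi_y(x)=y^{-n}\psi(x/y)$. For a bounded function $\phi$ on $\HH$, let
\[
\mathcal X_{j,T}\phi(\xi)=\int_{e^{-T}}^{e^{-j}}\bigl(\psi_y*\phi(\cdot,y)\bigr)(\xi)\,\frac{dy}y .
\]
This is the $X$-ray transform of a local average of $\phi$, taken along the geodesic segment from $w_j$ to $w_T$. We denote by $A_{yy}$ the last diagonal entry of $A$, and by $A_{xy}\in\RR^n$ the rest of its last column.

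\begin{prop}\label{prop-xray}
Let $F$ be as in Lemma \ref{lem-F}, let $F'\subset F$ be measurable, and let $0\leq j<T$. Then
\[
\Bigl|\int_{F'}\La_{j,T}\,d\xi-\frac i{2\la}\int_{F'}\Bigl(\mathcal X_{j,T}(\tilde VJ)+z\,\mathcal X_{j,T}(A_{yy}-J)\Bigr)d\xi\Bigr|\leq K .
\]
\end{prop}

\begin{proof}
Put $X=(x-\xi)/y$, so that $\om^2=(1+|X|^2)^{-1}$. In the frame $(y\partial_x,y\partial_y)$,
\[
\nabla y^s=sy^s\,(0,1),\qquad\nabla P=sP\,(-2\om^2X,\,1-2\om^2),\qquad y^sP=\om^{2s}.
\]
The terms of \eqref{born} in which $\chi_j$ or $\chi_T$ is differentiated are $O(1)$, by \eqref{geom}. In the other terms we replace $\chi_j$ by the indicator function of $\{y<e^{-j}\}$, and likewise for $\chi_T$. The two functions differ only in $\{y<e^{-j},\,t<j+1\}$, so by scaling the error is at most
\[
C\int_0^1\int_{\{x:\,|(x,y)|>1/e\}}\frac{y^{2\eps}}{|(x,y)|^{n+2\eps}}\,\frac{dx\,dy}y\leq C\eps^{-2}.
\]
Hence, up to $O(K)$, $\La_{j,T}$ equals
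\begin{equation}\label{conv}
\mathbf c(s)\int_{e^{-T}}^{e^{-j}}\!\!\int_{\RR^n}\om^{2s}\Bigl(\tilde VJ-z(J-1)+s^2(1-2\om^2)(A_{yy}-1)-2s^2\om^2X\cdot A_{xy}\Bigr)\frac{dx}{y^n}\,\frac{dy}y .
\end{equation}
The formula $\int_{\RR^n}\om^{2s}dX=\pi^{n/2}\Gamma(s-\frac n2)/\Gamma(s)$, applied to $s$ and to $s+1$, gives
\[
\mathbf c(s)\int\om^{2s}\,dX=\frac1{2s-n}=\frac i{2\la},\qquad
\mathbf c(s)\int s^2(1-2\om^2)\,\om^{2s}\,dX=\frac{s(n-s)}{2s-n}=\frac{iz}{2\la} .
\]
The kernel $\om^{2s+2}X$ is odd, so its integral vanishes. If we replace each kernel in \eqref{conv} by its integral times $\psi(X)$, we obtain exactly the $X$-ray transforms in the statement.

After integration over $F'$, the difference is a finite sum of terms
\begin{equation}\label{err}
\int_{e^{-T}}^{e^{-j}}\int_{\RR^n}\phi(x,y)\,(\eta_y*\one_{F'})(x)\,\frac{dx\,dy}y,\qquad \eta_y(x)=y^{-n}\eta(x/y).
\end{equation}
Here $|\phi|\leq C\mm$, and
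\[
\int\eta\,dX=0,\qquad|\eta|\leq C(1+|X|)^{-n-2\eps},\qquad|\nabla\eta|\leq C(1+|X|)^{-n-1}.
\]
The part of \eqref{err} outside $\Omega$ is $O(K)$, by the second bound in \eqref{saw}. The properties of $\eta$ imply that $|\hat\eta(\varsigma)|\leq C\min(\eps^{-1}|\varsigma|^\eps,|\varsigma|^{-1})$. So Plancherel's theorem gives
\[
\int_0^\infty\|\eta_y*\one_{F'}\|_{L^2(\RR^n)}^2\,\frac{dy}y\leq C\eps^{-3}|F'| .
\]
By the Cauchy--Schwarz inequality and the first bound in \eqref{saw}, the part of \eqref{err} inside $\Omega$ is also $O(K)$.
\end{proof}

\section{The Proof of Theorems \ref{main} and \ref{local}}

Fix a smooth function $\zeta$ of $|w|$ that equals $1$ for $|w|\leq2$ and vanishes for $|w|\geq3$. By \eqref{patch}, multiplication by $\zeta$ is bounded from $H^1(M)$ to $H^1(\HH)$, and in the opposite direction. Given $f_1,\dots,f_N\in L^2(M)$, we put
\[
u_i=\zeta(H-z)^{-1}f_i\in H^1(\HH).
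\]
If $f_i$ is supported in $\mathcal U\cap\{y>e^{-j}\}$, with $j\geq0$, then $Lu_i=0$ in $\{t>j\}$ for every $\xi\in F$.

\subsection{The Lower Bound at One Complex Energy}

\begin{lemma}\label{lem-source}
Let $N\geq1$, $\re\la_0\in I$ and $0<\im\la_0\leq\frac14$. There are $j\geq0$, sets $F_1,\dots,F_N\subset F$ of positive measure, and bounded functions $f_1,\dots,f_N$ with compact support in $\mathcal U\cap\{y>e^{-j}\}$, such that
\[
\Bigl|\det\Bigl(e^{\La_{j,T}(\xi_l,\la)}\,a_T(u_i;\xi_l)\Bigr)_{i,l=1}^N\Bigr|\geq c>0
\]
for all $\xi_l\in F_l$, all $\la=\la_0+i\delta$ with $0\leq\delta\leq\frac14$, and all $T\geq j+h_0$.
\end{lemma}

\begin{proof}
For these $\la$ every $K$ is bounded by a constant, and $Q_j(\xi,\eps)\leq Q_j(\xi,\im\la_0)$. By \eqref{saw} and dominated convergence, the last quantity tends to zero as $j\to\infty$, for almost every $\xi\in F$. By Egorov's theorem, the convergence is uniform on a set $F'\subset F$ of positive measure. Choose distinct density points $\xi_1^*,\dots,\xi_N^*$ of $F'$, and let
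\[
F_l=F'\cap\{|\xi-\xi_l^*|<e^{-j}\}.
\]
Let $B_l$ be the hyperbolic ball with center $(\xi_l^*,3e^{-j})$ and radius $r_0\leq1$. For large $j$, its closure lies in $\{|w|<2,\ y>e^{-j}\}$. We set
\[
f_l=J^{-1}\one_{B_l},\qquad U_l=R_0\one_{B_l}.
\]
In the rest of the proof $j\to\infty$, and all estimates are uniform in $\la$ and in $\xi\in F_l$.

The ball $B_l$ is at a bounded distance from $w_j=(\xi,e^{-j})$, so
\[
|U_l|+|\nabla U_l|\leq Ce^{-\sigma d(w,w_j)} .
\]
Hence $\|WU_l\|_{H^{-1}}\leq Cq_j\to0$. Also, the $H^1$ norm of $U_l$ tends to zero on any set whose distance to $B_l$ tends to infinity. As a functional on $H^1(M)$,
\[
(H-z)(\zeta U_l)-f_l=[L,\zeta]U_l+\zeta WU_l ,
\]
and the right side tends to zero. It follows from \eqref{res} that $\|u_l-U_l\|_{H^1}\to0$.

At the center of $B_l$ we have $|P|\geq ce^{\sigma j}$, and $|\nabla\log P|=|s|$ everywhere. So we can fix $r_0$, independent of $j$, such that $|\int_{B_l}P\,dv|\geq ce^{\sigma j}$. Lemma \ref{lem-free} and \eqref{crude} then give, for $\xi\in F_l$ and large $j$,
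\[
|a_j(u_l)|\geq ce^{\sigma j},\qquad|a_j(u_l)|+b_j(u_l)\leq Ce^{\sigma j}.
\]
If $i\neq l$, the distance from $B_i$ to the half-ball $\{t>j\}$ centered at $\xi\in F_l$ tends to infinity. So \eqref{crude} gives $|a_j(u_i)|+b_j(u_i)=o(e^{\sigma j})$.

We now apply Proposition \ref{prop-prop} to the matrix in the statement, divided by $e^{\sigma j}$. The moduli of its diagonal entries lie between two positive constants, and its other entries are $o(1)$, uniformly in $T$. It remains to fix $j$ large enough.
\end{proof}

\subsection{The Proof of Theorem \ref{local}}

Choose $I$ so that its interior contains $\{\la>0:\frac{n^2}4+\la^2\in\mathcal I\}$. Let $\mathcal T$ be the isosceles triangle in the upper half-plane with base $I$ and base angles $\alpha$. Fix an interior point $\la_0$, and let $\varpi$ be the harmonic measure of $\partial\mathcal T$ seen from $\la_0$. By the Schwarz--Christoffel formula, the density of $\varpi$ is bounded, is positive and continuous in the interior of $I$, and is $O(|\la-\la_*|^{\pi/\alpha-1})$ near each endpoint $\la_*$ of $I$. The exponents in our quantities $K$ depend only on $n$. So we can take $\alpha$ so small that $\mathcal T$ has height at most $\frac14$ and the $K$ in \eqref{Uup} below is $\varpi$-integrable on $\partial\mathcal T\setminus I$.

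Now fix $j$, $F_l$ and $f_l$ as in Lemma \ref{lem-source}. From here on, constants may depend on these choices. Let $\delta>0$ be small, and let $T\in[1/\delta,2/\delta]$. Then $T\geq j+h_0$ whenever $\eps\geq\delta$. Let $\mathbb E$ denote the average over $(\xi_1,\dots,\xi_N)\in F_1\times\dots\times F_N$, and define
\begin{align*}
\Phi(\la)&=\frac i{2\la}\,\mathbb E\sum_{l=1}^N\Bigl(\mathcal X_{j,T}(\tilde VJ)+z\,\mathcal X_{j,T}(A_{yy}-J)\Bigr)(\xi_l),\\
\Psi(\la)&=\mathbb E\log\bigl|\det\bigl(a_T(u_i;\xi_l)\bigr)\bigr|+\re\Phi(\la).
\end{align*}
By Proposition \ref{prop-xray},
\[
\Psi(\la)=\mathbb E\log\bigl|\det\bigl(e^{\La_{j,T}(\xi_l,\la)}a_T(u_i;\xi_l)\bigr)\bigr|+O(K).
\]
So Lemma \ref{lem-source} gives $\Psi(\la_0+i\delta)\geq-C$. By \eqref{res}, \eqref{crude} and \eqref{upper}, the entries in column $l$ of the last matrix are at most $K\exp(KQ_0(\xi_l,\eps))$. In view of \eqref{saw},
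\begin{equation}\label{Uup}
\Psi(\la)\leq K\qquad\text{for }\re\la\in I,\quad\delta\leq\eps\leq\tfrac12 .
\end{equation}
Both bounds are uniform in $\delta$ and $T$.

The determinant in the definition of $\Psi$ is holomorphic in $\la$ near the closure of $\mathcal T+i\delta$, and so is $\Phi$. We apply the sub-mean value inequality for each $(\xi_1,\dots,\xi_N)$ and then average. This gives
\[
\Psi(\la_0+i\delta)\leq\int_{\partial\mathcal T}\Psi(\la+i\delta)\,d\varpi(\la).
\]
By \eqref{Uup} and the choice of $\alpha$, the two upper sides contribute at most $C$. Therefore
\begin{equation}\label{base}
\int_I\Psi(\la+i\delta)\,d\varpi(\la)\geq-C .
\end{equation}

The $X$-ray transforms in $\Phi$ are real, independent of $\la$, and $O(T)$. So $\re\Phi=0$ on $I$, and $|\re\Phi(\la+i\delta)|\leq CT\delta\leq C$ for $\la\in I$. Let $\mathcal G_T$ be the Gram matrix of the functions $a_T(u_i;\cdot)$ in $L^2(\RR^n)$. Then
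\[
\int_{(\RR^n)^N}\bigl|\det\bigl(a_T(u_i;\xi_l)\bigr)\bigr|^2\,d\xi_1\cdots d\xi_N=N!\,\det\mathcal G_T .
\]
By Jensen's inequality, $2\Psi\leq\log\det\mathcal G_T+C$ on $I+i\delta$. We insert this in \eqref{base} and average over $T$. Since $\log\det$ is concave,
\begin{equation}\label{gram}
\int_I\log\det\Bigl(\delta\int_{1/\delta}^{2/\delta}\mathcal G_T(\la+i\delta)\,dT\Bigr)d\varpi(\la)\geq-C .
\end{equation}

Next we compare this matrix with the Poisson integral of $\mu$,
\[
\mathcal M_{il}(\la)=\frac1\pi\int\frac{\im z}{|E-z|^2}\,d\mu_{il}(E)=\frac{\im z}\pi\bigl((H-z)^{-1}f_i,(H-z)^{-1}f_l\bigr)_{L^2(M)} .
\]
If $(H-z)u=f$, then $\|u\|_{H^1(M)}^2\leq C(\|u\|_{L^2(M)}^2+\|f\|_{L^2(M)}^2)$. So Lemma \ref{lem-flux}, applied with $\eps=\delta$ to linear combinations of the $u_i$, gives the matrix inequality
\[
\delta\int_{1/\delta}^{2/\delta}\mathcal G_T(\la+i\delta)\,dT\leq C\bigl(\mathcal M(\la+i\delta)+\delta\operatorname{Id}\bigr),\qquad\la\in I .
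\]
It follows from \eqref{gram} that, for all small $\delta$,
\begin{equation}\label{final}
\int_I\log\det\bigl(\mathcal M(\la+i\delta)+\delta\operatorname{Id}\bigr)\,d\varpi(\la)\geq-C .
\end{equation}

Finally, let $\delta\downarrow0$. The point $\frac{n^2}4+(\la+i\delta)^2$ approaches the real axis nontangentially. So Fatou's theorem gives $\mathcal M(\la+i\delta)\to\mu'(\frac{n^2}4+\la^2)$ for almost every $\la\in I$. Since $\mu$ is finite, $\int_I\operatorname{Tr}\mathcal M(\la+i\delta)\,d\la\leq C$. Hence the positive parts of the integrands in \eqref{final} are bounded in $L^2(I)$, and their integrals converge. Applying Fatou's lemma to the negative parts, we conclude that
\[
\int_I\log\det\mu'\bigl(\tfrac{n^2}4+\la^2\bigr)\,d\varpi(\la)\geq-C .
\]
The positive part of this integrand is integrable, and the density of $\varpi$ is bounded below on compact subsets of the interior of $I$. This proves \eqref{szego}.

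In particular, $\mu'(E)$ has rank $N$ for almost every $E\in\mathcal I$. In a direct integral representation of the absolutely continuous part of $H$, $\mu'(E)$ is the Gram matrix of $N$ vectors in the fiber over $E$. So almost every fiber over $\mathcal I$ has dimension at least $N$. Since $N$ and $\mathcal I$ are arbitrary, Theorem \ref{local} is proved. \qed

\subsection{The Proof of Theorem \ref{main}}

Take $(M,g)=(\HH,g_0)$, so that $\mm\leq|V|$. The cones $\mathcal C(\xi)$ with $|\xi|<1$ lie in $\{|x|<2,\ y<1\}$, where $y\leq Ce^{-r}$ by \eqref{dist}. Therefore
\[
\int_{|\xi|<1}\int_{\mathcal C(\xi)}\mm^2\,dv\,d\xi\leq C\int_{\{|x|<2,\ y<1\}}V^2y^n\,dv\leq C\int_{\HH} V^2e^{-nr}\,dv<\infty .
\]
So \eqref{cone} holds for almost every $\xi$ with $|\xi|<1$, and Theorem \ref{local} applies. \qed

\section{The Proof of Theorem \ref{surface}}

Since $\kappa<0$ and $\kappa\to-1$ at infinity, $\kappa$ lies between two negative constants. We use Yau's form of the Schwarz lemma \cite{Yau}. It states that a holomorphic map from a complete surface $(M_1,g_1)$ with curvature at least $-k_1$, $k_1\geq0$, to a surface $(M_2,g_2)$ with curvature at most $-k_2<0$ pulls $g_2$ back to at most $(k_1/k_2)g_1$.

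Taking $k_1=0$, we see that $M$ is not conformal to the plane. By the uniformization theorem we may assume that $M=\mathbb H^2$ and $g=e^{2\varphi}g_0$. The same lemma, applied to the identity map in both directions, shows that $\varphi$ is bounded. In particular, \eqref{patch} holds and $|\kappa+1|\leq C(1+r)^{-\gamma}$.

The curvature equation $\kappa e^{2\varphi}=\Delta_{g_0}\varphi-1$ can be written as
\[
(\Delta_{g_0}+m)\varphi=(\kappa+1)e^{2\varphi},\qquad m=\frac{e^{2\varphi}-1}\varphi\geq c>0 ,
\]
where $m=2$ at the zeros of $\varphi$. The function $\log\cosh r$ is smooth and has bounded gradient and Laplacian. So, if $\varrho=C_0+\log\cosh r$ with $C_0$ large,
\[
(\Delta_{g_0}+m)\varrho\geq0,\qquad(\Delta_{g_0}+m)\varrho^{-\gamma}\geq\tfrac c2\,\varrho^{-\gamma}.
\]
Hence, for a large constant $C_1$ and every $\delta>0$, the functions $C_1\varrho^{-\gamma}+\delta\varrho\pm\varphi$ are supersolutions of $\Delta_{g_0}+m$ that tend to $+\infty$ at infinity. They cannot have a negative minimum, so they are nonnegative. Letting $\delta\downarrow0$, we obtain $|\varphi|\leq C(1+r)^{-\gamma}$.

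Thus $\mm\leq C(1+r)^{-\gamma}$. Since $r\geq|\log y|$ and $\gamma>\frac12$,
\[
\int_{\mathcal C(\xi)}\mm^2\,dv\leq C\int_0^1(1+|\log y|)^{-2\gamma}\,\frac{dy}y<\infty
\]
for every $\xi$. The result now follows from Theorem \ref{local} with $n=1$ and $V=0$. \qed

\end{document}
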